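\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cc}{\operatorname{curl\,curl}}

\begin{document}
\title{Ground states of thin axially compressed cylinders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the least elastic energy of a cylindrical shell of thickness $h$, shortened by a fraction $\lambda$ of its length, is of order $\min\{\lambda^2,h^2\lambda^{1/3}\}$ up to a factor $h^{-o(1)}$. This holds for all $\lambda\le1$ in the von K\'arm\'an--Donnell theory and for $\lambda\le h$ in three-dimensional nonlinear elasticity. In the former, the unbuckled state ceases to be the ground state at $\lambda=h^{6/5+o(1)}$. The proof combines a quantitative isometry constraint with a folding construction.
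\end{abstract}

\section{Introduction}

The axially compressed cylinder is the standard example of a structure whose failure is not predicted by linear stability analysis. For unit radius and thickness $h$, the uniformly compressed state is linearly stable until the relative shortening $\lambda$ reaches a value of order $h$, see \cite{GH}. Real shells buckle much earlier. Von K\'arm\'an and Tsien \cite{KT} traced this to buckled states far from the unbuckled one, and Tsien \cite{Tsien} proposed to measure the strength of the shell by the least shortening at which such a state has lower energy. This ``Maxwell strain'' has been computed for various families of shapes, see {\it e.g.} \cite{HL}, \cite{GP}. To our knowledge, its order of magnitude as $h\to0$ has remained unknown, and so has the scaling of the minimal energy beyond it.

Two rigorous results come closest. Hor\'ak, Lord and Peletier \cite{HLP} smoothed the diamond pattern of Yoshimura \cite{Yoshimura} to show that, on sufficiently large rescaled domains, states of lower energy exist at any fixed fraction of the classical load. Tobasco \cite{Tobasco} studied the scaling of the minimal energy for a cylinder that encloses a rigid core, which forbids inward displacements. For a core of the same radius as the shell he proved the upper bound $C\min\{\lambda^2,h\lambda\}$, and a lower bound that matches it when $\lambda\le h^{6/5}$. His lower bounds use the core, and the problem with a smaller core, or none, was left open.

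Here we treat the cylinder without a core. We show that in the von K\'arm\'an--Donnell theory the minimal energy $m_{\rm D}$ and the Maxwell strain $\lambda_{\rm M}$ satisfy, for every $\e>0$,
\begin{gather*}
c\min\{\lambda^2,h^2\lambda^{1/3}\}\le m_{\rm D}(h,\lambda)\le\min\{\lambda^2,C_\e h^{2-\e}\lambda^{1/3}\},\\
c\,h^{6/5}\le\lambda_{\rm M}(h)\le C_\e h^{6/5-\e}.
\end{gather*}
This is Theorem \ref{mainD}. Thus the Maxwell strain is smaller than the classical buckling strain by the factor $h^{1/5+o(1)}$. Theorem \ref{main3d} gives the same energy law in three-dimensional nonlinear elasticity for $\lambda\le h$, a range that contains the transition. For larger $\lambda$ our three-dimensional bounds do not match. The factor $h^{-\e}$ cannot be dropped altogether (Remark \ref{loss}), and we do not determine its optimal replacement.

The lower bound develops an idea that Cherdantsev and Cherednichenko \cite{CC} introduced in the homogenisation of plates. They mollify a deformation on the scale of the thickness, which produces second derivatives, and write the determinant of these in divergence form. In the limit they obtain the constraint $\det({\rm II}+\nabla^2\psi)=0$ for a periodic corrector $\psi$, and they show that it forces $\psi$ to be constant along the generators of the surface. For a cylinder this means that no isometry of finite bending energy can shorten it. In Sections \ref{smoothing} and \ref{constraint} we turn this statement into an estimate. The new step is a second mollification, on the scale $\lambda^{1/3}$, combined with the fact that the shortening is shared equally among the generators.

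The upper bound is given by a single ring of flat facets of size $\lambda^{1/3}$. The facets refine self-similarly towards the undeformed cylinder, in the manner of the branching patterns of \cite{KM}. Rounding the creases by the ridges of Conti and Maggi \cite{CM} (see \cite{Vizzari} for von K\'arm\'an plates) would formally cost $h^{5/3}\lambda^{5/9}$, which gives the exponent $15/13$ in place of $6/5$. In Section \ref{origami} we therefore first split each crease into many weaker ones. The tools are mirror reflections, as used by Pogorelov \cite{Pogorelov}, the extension theorem of Brehm \cite{Brehm}, and a variant of the change of variables of Minty \cite{Minty}.

We write $\|\cdot\|$ for the $L^2$-norm and $\cc G:=\partial_{22}G_{11}-2\partial_{12}G_{12}+\partial_{11}G_{22}$. Positive constants $c,C$ may change from line to line. They depend only on the length of the cylinder and on the material, unless a subscript indicates otherwise.

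\section{Setting of the problem}

Fix $L>0$, let $\omega:=(\R/L\mathbb Z)\times(\R/2\pi\mathbb Z)$, with $x_1$ the axial variable, and let $h,\lambda\in(0,1]$. We identify functions on $\omega$ with periodic functions on $\R^2$.

In the von K\'arm\'an--Donnell theory the tangential displacement is $u-\lambda x_1e_1$, where $u\in H^1(\omega;\R^2)$, and the inward normal displacement is $w\in H^2(\omega)$. We set
\begin{gather*}
E(u,w):=\sym\nabla u+\tfrac12\nabla w\otimes\nabla w-w\,e_2\otimes e_2,\\
\mathcal D(u,w):=\frac1{|\omega|}\int_\omega|E(u,w)-\lambda e_1\otimes e_1|^2+h^2|\nabla^2w|^2,
\end{gather*}
and $m_{\rm D}(h,\lambda):=\inf\mathcal D$. The unbuckled state $u=0$, $w=0$ has energy $\lambda^2$. Since
\[
\mathcal D(u,w)-\lambda^2=\frac1{|\omega|}\int_\omega|E(u,w)|^2+h^2|\nabla^2w|^2-\lambda(\partial_1w)^2,
\]
it is a global minimiser if and only if $\lambda$ does not exceed the Maxwell strain
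\[
\lambda_{\rm M}(h):=\inf_{\partial_1w\ne0}\frac{\|E(u,w)\|^2+h^2\|\nabla^2w\|^2}{\|\partial_1w\|^2}.
\]
If $E$ is linearised, the least value of this quotient on a Fourier mode $k$ is $k_1^2|k|^{-4}+h^2|k|^4k_1^{-2}\ge2h$. Hence the unbuckled state is linearly stable for $\lambda<2h$.

For the three-dimensional problem let
\[
\sigma(x_1,x_2):=(x_1,\sin x_2,-\cos x_2),\qquad \tau:=\partial_2\sigma,\qquad n:=e_1\wedge\tau,
\]
so that $\partial_2\tau=n$ and $\partial_2n=-\tau$. The shell is parametrised by $\Phi:=\sigma+x_3n$ with $x_3\in I:=(-h/2,h/2)$. A deformation $f\in H^1_{\rm loc}$ is admissible if $f-(1-\lambda)x_1e_1\in H^1(\omega\times I;\R^3)$. Injectivity is not required. The energy is
\[
\mathcal N(f):=\frac1h\int_{\omega\times I}W\bigl(\nabla f(\nabla\Phi)^{-1}\bigr)\det\nabla\Phi\,dx,
\]
where $W$ is a Borel function with $c\dist^2(F,{\rm SO}(3))\le W(F)\le C\dist^2(F,{\rm SO}(3))$. We denote the infimum by $m_{\rm 3d}(h,\lambda)$.

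Deformations with clamped ends extend periodically, and those constructed below are rigid translations at the two ends. Our energy bounds therefore also hold for clamped cylinders.

\section{Smoothing and second gradients}\label{smoothing}

Let $\varphi_\ell$ be a standard mollifier on $\R^2$ supported in the disc of radius $\ell\le1$. By a grid of size $\ell$ we mean a partition of $\omega$ into rows and columns of equal rectangles $Q$ with sides between $c\ell$ and $\ell$. The rectangle $Q^*$ is obtained by moving each side of $Q$ outwards by $\ell$. The next statement adapts \cite[Theorem 3.2]{CC} to the cylinder.

\begin{theorem}\label{smooth}
Let $f$ be admissible and $B:=h^{-2}\mathcal N(f)\le1$. There is a smooth map $d:\R^2\to\R^3$ such that $d+\lambda x_1e_1$ is periodic with zero mean, and
\[
\|\nabla d\|^2_{H^1(\omega)}\le CB,\qquad\|G\|^2\le Ch^2B,
\]
where $2G:=(\nabla\sigma+\nabla d)^\top(\nabla\sigma+\nabla d)-{\rm Id}$.
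\end{theorem}

\begin{proof}
Take a grid of size $h$, and let $\eta_Q^2$ be the mean of $\dist^2(\nabla f(\nabla\Phi)^{-1},{\rm SO}(3))$ over $Q^*\times I$. Then $\sum_Q\eta_Q^2\le CB$. The sets $\Phi(Q^*\times I)$ are uniformly bi-Lipschitz images of a cube of side $h$. By the rigidity estimate of \cite{FJM} there are rotations $R_Q$ such that the mean of $|\nabla f-R_Q\nabla\Phi|^2$ over $Q^*\times I$ is at most $C\eta_Q^2$.

For adjacent rectangles this gives $|R_Q-R_{Q'}|\le C(\eta_Q+\eta_{Q'})$. By the discrete Poincar\'e inequality, $\sum_Qh^2|R_Q-R|^2\le CB$ for some rotation $R$. The mean of $\partial_1f$ is $(1-\lambda)e_1$, so $|Re_1-(1-\lambda)e_1|\le C\sqrt B$. As $|Re_1|=1$, also $|Re_1-e_1|\le C\sqrt B$. After rotating $f$ about the axis we may therefore assume that
\[
\sum_Qh^2|R_Q-{\rm Id}|^2\le CB.
\]
Let $d$ be the convolution of $\varphi_h$ with $h^{-1}\int_I(f-\Phi)\,dx_3$, shifted by a suitable constant. On $Q$ we have
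\begin{align*}
\nabla d&=(R_Q-{\rm Id})\,\varphi_h*\nabla\sigma+O(\eta_Q),\\
\nabla^2d&=(R_Q-{\rm Id})\,\varphi_h*\nabla^2\sigma+O(\eta_Q/h),
\end{align*}
which gives the first bound. Further, $\nabla\sigma+\nabla d=R_Q\nabla\sigma+O(\eta_Q+h|R_Q-{\rm Id}|)$. Since $\eta_Q\le C$, it follows that $|G|\le C(\eta_Q+h|R_Q-{\rm Id}|)$ on $Q$, which gives the second.
\end{proof}

\section{A quantitative form of the isometry constraint}\label{constraint}

For a vector-valued $d$ we write $\det\nabla^2d:=\partial_{11}d\cdot\partial_{22}d-|\partial_{12}d|^2$. Every smooth map $F$ satisfies $\det\nabla^2F=-\frac12\cc(\nabla F^\top\nabla F)$, which is the identity behind \cite[Theorem 5.1]{CC}. For $F=\sigma+d$ and $w=d\cdot n$ it reads
\begin{equation}\label{gauss}
\partial_{11}w+\det\nabla^2d=-\cc G.
\end{equation}
In the von K\'arm\'an--Donnell theory (\ref{gauss}) holds in the sense of distributions with $d=w$ and $G=E(u,w)$. Its left-hand side is then $\det(e_2\otimes e_2+\nabla^2w)$.

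\begin{theorem}\label{key}
Suppose that $w\in H^2(\omega)$, $\nabla d\in H^1(\omega)$ and $G\in L^2(\omega)$ satisfy (\ref{gauss}), and that $|\partial_1w|\le|\partial_1d|$. Set
\[
D(x_2):=\int_0^L|\partial_1d|^2dx_1,\qquad S:=\|G\|^2+\|D\|^2,\qquad B:=\|\nabla^2w\|^2+\|\nabla^2d\|^2.
\]
Then for all $\ell\in(0,1]$
\begin{equation}\label{keyest}
\|\partial_1w\|^2\le C\bigl(\ell^2B+\ell^{-1/2}\sqrt{SB}\bigr).
\end{equation}
\end{theorem}

\begin{proof}
We write $\det\nabla^2d=\partial_1(\partial_1d\cdot\partial_{22}d)-\frac12\partial_{22}|\partial_1d|^2$ and test (\ref{gauss}) with $v:=\varphi_\ell*w$. This yields
\[
\int_\omega\partial_1v\,\partial_1w=\int_\omega G:\operatorname{cof}\nabla^2v-\int_\omega\Bigl(\partial_1v\;\partial_1d\cdot\partial_{22}d+\tfrac12\partial_{22}v\,|\partial_1d|^2\Bigr).
\]
Since $\|\partial_1v-\partial_1w\|\le\ell\sqrt B$, the left-hand side is at least $\frac12\|\partial_1w\|^2-\frac12\ell^2B$. The first integral on the right is at most $\sqrt{SB}$.

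For the last integral take a grid of size $\ell$ and put
\[
m_Q:=\int_{Q^*}|\partial_1d|^2,\qquad B_Q:=\int_{Q^*}|\nabla^2w|^2+|\nabla^2d|^2.
\]
On $Q$ we have $|\partial_1v|\le C\ell^{-1}\sqrt{m_Q}$ and $|\partial_{22}v|\le C\ell^{-1}\sqrt{B_Q}$. Hence the modulus of the integral is at most
\[
C\ell^{-1}\sum_Qm_Q\sqrt{B_Q}\le C\ell^{-1}\sqrt B\,\Bigl(\sum_Qm_Q^2\Bigr)^{1/2}.
\]
Consider the rectangles for which $Q^*$ projects onto the same interval $J$ of the $x_2$-axis. The sum of $m_Q^2$ over them is at most $C(\int_JD)^2\le C\ell\int_JD^2$. Summing over $J$ gives $\sum_Qm_Q^2\le C\ell S$, and (\ref{keyest}) follows.
\end{proof}

\section{The structure of piecewise affine isometries}\label{origami}

In this section we work with fields $\phi=(U,V)$ on open subsets of the plane, with values in $\R^2\times\R$, and with the flat strain
\[
E_0(\phi):=\sym\nabla U+\tfrac12\nabla V\otimes\nabla V.
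\]
An {\bf origami} is a continuous field that is affine, with $E_0=0$, on each piece of a locally finite partition into polygons. Our goal is Theorem \ref{regularise}, which removes the creases of an origami at a cost of order $h^{2-\e}$.

\subsection{Auxiliary observations}

Direct calculation shows that the following operations preserve the equation $E_0=0$.

A {\bf change of frame} replaces $(U,V)$ by
\[
\bigl(U-Va-\tfrac12(a\cdot x)a+Zx+b,\ V+a\cdot x+b_0\bigr),
\]
with $a,b\in\R^2$, $b_0\in\R$ and $Z$ skew-symmetric. It leaves $E_0$ and $\nabla^2V$ unchanged.

A {\bf copy} of $(U,V)$ with chart $\xi(x)=Ax+b$ and height $z\ne0$ is the field $(z^2A^\top U\circ\xi,\ zV\circ\xi)$, written in any frame. Its distortion is $|A||A^{-1}|$.

The {\bf reflection} in an affine function $l$ is $(U+2(V-l)\nabla l,\ 2l-V)$. It may be applied on any region on whose boundary $V=l$.

Where $\nabla V$ does not jump, neither does $\nabla U$, since a skew-symmetric matrix cannot have rank one. The jump set of $\nabla V$ consists of straight {\bf creases}. They end at {\bf vertices}, the points near which this set is not a line. In a suitable frame, called the frame of the crease $\gamma$, the origami equals $(-\frac12\alpha_\gamma^2\eta\nabla\eta,\pm\alpha_\gamma|\eta|)$ near the interior of $\gamma$. Here $\eta$ is the signed distance to the line of $\gamma$, and $\alpha_\gamma>0$ is the {\bf amplitude}.

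On $\R^5$ consider the quadratic form $q(x,U,V):=x\cdot U+\frac12V^2$. For a field $\phi$ put $q[x,y]:=q(x-y,\phi(x)-\phi(y))$. If $\phi$ is affine, then $q[x,y]=E_0(\phi)(x-y)\cdot(x-y)$. If $\phi$ is Lipschitz on the segment $[x,y]$, with direction $\theta$, the Cauchy--Schwarz inequality shows that
\begin{equation}\label{short}
\theta\cdot\partial_\theta U+\tfrac12(\partial_\theta V)^2=0\ \text{ on }[x,y]\quad\Longrightarrow\quad q[x,y]\le0.
\end{equation}

The next lemma is a small-slope analogue of Fenchel's lemma on closed spherical curves.

\begin{lemma}\label{pointed}
At each vertex $v$ there is an affine function $l$ with $l(v)=V(v)$ such that $V-l$ has no other zeros near $v$.
\end{lemma}

\begin{proof}
Let $v=0$ and $\phi(0)=0$. In polar coordinates $V=rf(\theta)$ and $U=r(f_1(\theta)e_r+f_2(\theta)e_\theta)$. The equations $f_1+f^2/2=0$ and $f_1+f_2'+f'^2/2=0$ imply $\int_0^{2\pi}(f'^2-f^2)=0$.

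Suppose that the origin lies in the convex hull of the curve $(\cos\theta,\sin\theta,f(\theta))$. This curve is connected, so by the Fenchel--Bunt form of Carath\'eodory's theorem \cite{Eggleston} the origin is a convex combination of at most three of its points. These lie on the graph of a linear function. After a change of frame, $f$ therefore vanishes at points that cut the circle into arcs of length at most $\pi$. Wirtinger's inequality holds on each arc and must be an equality. Hence $V$ is linear on each of two complementary half-planes, and $v$ is not a vertex.

Thus $a\cdot e_r+a_0f>0$ for some $a\in\R^2$, $a_0\in\R$ and all $\theta$. Necessarily $a_0\neq0$, and we take $l=-a\cdot x/a_0$.
\end{proof}

Let $g$ be an even Lipschitz function with $g(t)=|t|$ for $|t|\ge1$ and $\int_{-1}^1g'^2=2$. The field
\[
P_g:=\Bigl(-\tfrac12e_2\int_0^{x_2}g'^2,\ g(x_2)\Bigr)
\]
has zero strain, and for $|x_2|\ge1$ it coincides with the straight fold $P:=(-\frac12x_2e_2,|x_2|)$. We use the profiles
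\begin{equation}\label{profile}
g(t)=\tfrac12(1+t^2)+\vartheta(1-t^2)^2,\qquad|t|\le1,
\end{equation}
and their piecewise affine interpolants at the points of $k^{-1}\mathbb Z$, $k\in\mathbb N$. In each case $\int_{-1}^1g'^2$ is less than $2$ for $\vartheta=0$ and greater than $2$ for $\vartheta=2$. We choose $\vartheta\in(0,2)$ so that it equals $2$.

Denote by $\phi_\pm$ the origami obtained from $P$ by reflecting the region $\{x_1>\pm|x_2|\}$ in $l=\pm x_1$. Any crease can be made to end at a copy of $\phi_+$ or $\phi_-$. Indeed, take $v$ and $l$ as in Lemma \ref{pointed} and a small $\kappa>0$. Reflect the component of $\{|V-l|<\kappa\}$ that contains $v$ in $l+\kappa$ or $l-\kappa$, according to the sign of $V-l$. We call this {\bf capping} $v$ at height $\kappa$.

Let $\gamma$ be a crease at $v$ and let $\rho>0$. In the frame of $\gamma$ we have $V=z|\xi_2|$, where $\xi_2:=\eta/\rho$ and $|z|=\alpha_\gamma\rho$. Write the function in which we reflect as $\pm z\xi_1$, with the sign chosen so that $\xi_1$ increases towards $v$. Near the point where $\gamma$ meets the boundary of the cap, the new origami is a copy of $\phi_\pm$ with chart $\xi$. The outer part of $\gamma$ corresponds to the negative $\xi_1$-axis.

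\subsection{Splitting of a crease}

We use Brehm's theorem \cite{Brehm}: a $1$-Lipschitz map from a finite subset of $\R^2$ to $\R^3$ extends to a continuous map of $\R^2$ that preserves distances on each piece of a locally finite partition into polygons. For $K\ge3$ set
\[
H:=\{x_1\le-K,\ |x_2|\le3\},\qquad\mathcal K:=[-2K,2K]^2\cup\{x_1\le0,\ |x_2|\le6\}.
\]

\begin{lemma}\label{split}
There are absolute constants $K,C_0\ge3$ and $c_0\in(0,1/16)$ such that for every $k\in\mathbb N$ there exist origami $\psi_+,\psi_-$ on $\R^2$, with finitely many pieces and the following properties.
\begin{enumerate}
\item Outside $[-K,K]^2\cup H$ one has $\psi_\pm=\phi_\pm$.
\item In $H$ both $\psi_\pm$ equal the same field $P_k$, which depends only on $x_2$ and has $U_1=0$. It has at most $3k$ creases, of amplitudes at most $C_0/k$.
\item In $\psi_\pm$ each of these creases continues to a vertex $v_i$. On the set $(\xi^i)^{-1}(\mathcal K)$ the field $\psi_\pm$ is a copy of $\phi_+$ with chart
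\[
\xi^i(x):=\frac k{c_0}\diag\Bigl(\frac1{16},1\Bigr)(x-v_i).
\]
These sets are disjoint and lie in $[-K,K]^2\cup H$. The other three creases at $v_i$ are bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf The field outside a pentagon.} Let $T\ge8$ be a large absolute constant. Let $\Pi$ be the pentagon with corners
\[
(-2T,-2),\quad(\pm T,-T),\quad(2T,0),\quad(\pm T,T),\quad(-2T,2),
\]
the sign being that of $\phi_\pm$, and let $H_0:=\{x_1\le-2T,\ |x_2|\le2\}$. Outside $\Pi\cup H_0$ we take the field $\phi_\pm$.

In $H_0$ we start from $P_g$, where $g$ is the interpolant of (\ref{profile}). Its creases are lines $x_2=t_i\in k^{-1}\mathbb Z\cap[-1,1]$. In the frame of the $i$-th crease $V=a_i|x_2-t_i|$, with $0<|a_i|\le C/k$. Put $y:=x_1+2T+1/k$. In this frame we reflect the sector $\{8|x_2-t_i|<y\}$ in $a_iy/8$. The sectors are disjoint within $H_0$, so we obtain an origami outside $\Pi$.

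By nodes we mean the corners of $\Pi$ and the points where creases meet its left side. Between consecutive nodes the field is affine and $q=0$. We claim that $q\le0$ for all pairs of nodes.

For two nodes on the left side, or two of the other three corners, this follows from (\ref{short}). Now let $x$ lie on the left side. At the corners with $|x_2|=T$ the field agrees with $P_g$, and the segment from $x$ to such a corner has slope at least $1/4$ in modulus. If $x$ lies in no sector, we apply (\ref{short}) to $P_g$. If $x$ lies in the $i$-th sector, the segment leaves this sector, prolonged to the right, at a point where $y\le3/k$ and hence $|x_2-t_i|\le3/(8k)$. We then apply (\ref{short}) to the field that equals the reflection of $P_g$ before this point and $P_g$ after it.

Finally, at $(2T,0)$ we have $U=-4Te_1$ and $V=\pm4T$, while the values at $x$ are bounded independently of $T$ and $k$. For this pair $q=-16T^2+8T^2+O(T)$, which is negative for large $T$. This proves the claim.

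{\bf Filling the pentagon.} In $\R^5$ introduce the linear coordinates
\[
X:=x-\tfrac12\delta^2U\in\R^2,\qquad Y:=(x+\tfrac12\delta^2U,\ \delta V)\in\R^3,
\]
so that $|Y|^2-|X|^2=2\delta^2q$. Extend the field to $\Pi$ in any continuous piecewise affine way, and take $\delta>0$ so small that $x\mapsto X$ is a homeomorphism of the plane.

Outside $X(\Pi)$ the map $X\mapsto Y$ preserves distances on each piece, and by the claim it is $1$-Lipschitz on the nodes. Inside $X(\Pi)$ we replace it by a Brehm extension of its values at the nodes. This extension is $1$-Lipschitz and preserves the distance between consecutive nodes. It is therefore affine between them, and the two maps agree on the boundary.

The graph of the resulting map is a polyhedral surface $\Sigma\subset\R^5$, homeomorphic to the plane, with finitely many faces. The form $q$ vanishes on the directions of each face. Since the map is $1$-Lipschitz, $q\le0$ on the difference of any two points of $\Sigma$, and equality implies that the segment joining them lies in $\Sigma$.

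{\bf Making $\Sigma$ a graph over the $x$-plane.} Some faces may have degenerate projections. We remove the degeneracy by a symmetry of $q$. In the coordinates $(x_1,x_2,U_1,U_2,V)$ the graph of $\phi_\pm$ is the cone with consecutive edges
\begin{align*}
b_1&=(-1,0,0,0,0),& b_2&=(\pm1,1,0,-\tfrac12,1),\\
b_3&=(1,0,-2,0,\pm2),& b_4&=(\pm1,-1,0,\tfrac12,1).
\end{align*}
Together with $b_0=(0,1,0,\frac12,0)$ they form a basis. In the corresponding coordinates $q=\frac12\zeta_0^2+2\zeta_1\zeta_3+2\zeta_2\zeta_4$. For $\mu,\nu>0$ the map
\[
\Theta:\ (\zeta_0,\dots,\zeta_4)\mapsto(\zeta_0,\ \mu\zeta_1,\ \nu\zeta_2,\ \mu^{-1}\zeta_3,\ \nu^{-1}\zeta_4)
\]
preserves $q$ and the cone. We have
\[
x_1\circ\Theta=-\mu\zeta_1+\mu^{-1}\zeta_3\pm(\nu\zeta_2+\nu^{-1}\zeta_4),\qquad x_2\circ\Theta=\zeta_0+\nu\zeta_2-\nu^{-1}\zeta_4.
\]
Thus $d(x_1\circ\Theta)\wedge d(x_2\circ\Theta)$ is a Laurent polynomial in $\mu,\nu$. Its nine coefficients are non-zero multiples of the forms $d\zeta_i\wedge d\zeta_j$ other than $d\zeta_1\wedge d\zeta_3$. The only plane on which they all vanish is spanned by $b_1$ and $b_3$, and $q$ does not vanish on this plane. Hence there are $(\mu,\nu)$ arbitrarily close to $(1,1)$ for which, for both signs, all faces of $\Theta\Sigma$ project non-degenerately onto the $x$-plane.

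The projection of $\Theta\Sigma$ is then injective. Indeed, the difference of two points with the same $x$ has $q\ge0$, so the segment joining them would lie in $\Theta\Sigma$, and some face would be degenerate. The projection is also proper, and therefore a homeomorphism onto $\R^2$. Thus $\Theta\Sigma$ is the graph of an origami.

Put $K:=3T$. For $(\mu,\nu)$ close to $(1,1)$ this origami has Property 1. The map $\Theta$ preserves the hyperplane $\{U_1=0\}=\{\zeta_3=0\}$ and the direction $b_1$, and its action on this hyperplane modulo $b_1$ is the same for both signs. This gives Property 2.

{\bf Capping the new vertices.} Before $\Theta$ is applied, in the disc of radius $1/(2k)$ around the tip of the $i$-th sector, and in the frame of the $i$-th crease,
\[
V/a_i-y/16\ge\tfrac12\max\{|x_2-t_i|,\ |y|/8\}.
\]
We can thus cap the tip inside this disc by reflecting in $a_i(y/16+1/(100k))$. The same is possible after $\Theta$ is applied, with the perturbed tip, frame and $a_i$, provided that $(\mu,\nu)$ is close enough to $(1,1)$. The $i$-th crease then ends at the point $v_i$ where $y=-4/(25k)$. Within distance $1/(10k)$ of $v_i$ the field is a copy of $\phi_+$ with chart $\xi^i$. Property 3 follows with $c_0:=1/(400K)$.
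\end{proof}

We say that a crease is {\bf prepared with width $\rho$} if the following holds. At each of its ends the origami is a copy of $\phi_+$ or $\phi_-$ on the square $[-2K,2K]^2$ of the chart, and the crease corresponds to the negative $\xi_1$-axis. The two copies have the same coordinate $\xi_2=\eta/\rho$, and hence the same height. The squares are disjoint, and the strip $|\xi_2|\le6$ between them contains no other crease.

To {\bf split} a prepared crease, we insert the copies of $\psi_\pm$ at its ends and the copy of $P_k$ between them. The last copy does not depend on the choice of $\xi_1$, so the three parts fit together. By Lemma \ref{split}, a crease of amplitude $\alpha$ is replaced by at most $3k$ parallel creases of amplitudes at most $C_0\alpha/k$, each prepared with width $c_0\rho/k$. In addition, at most $C_k$ creases appear in the two squares.

\subsection{Regularisation of origami}

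\begin{definition}\label{regular}
Let $\Lambda\ge2$. An origami on an open set $\mathcal O$, whose creases are compact segments, is {\bf $\Lambda$-regular} if it is equipped with positive numbers $r_\gamma\le\min\{|\gamma|,\Lambda/\alpha_\gamma\}$ such that:

a) The $r_\gamma/\Lambda$-neighbourhoods $N_\gamma$ of the creases lie in $\mathcal O$, and disjoint creases have disjoint neighbourhoods;

b) Two creases with a common vertex make an angle of at least $1/\Lambda$, and satisfy $r_\gamma\le\Lambda r_{\gamma'}$ and $\alpha_\gamma\le\Lambda\alpha_{\gamma'}$;

c) At each vertex $v$ the function $l$ of Lemma \ref{pointed} can be chosen so that $|V-l|\ge\alpha_\gamma|x-v|/\Lambda$ near $v$, for all creases $\gamma$ at $v$.

A field $(U',V')$ is {\bf $M$-close} to the origami if it agrees with it outside $\bigcup_\gamma N_\gamma$ and if on each $N_\gamma$, in the frame of $\gamma$, one has $|\nabla V'|^2+|\nabla U'|\le M\alpha_\gamma^2$.
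\end{definition}

By b), at most $2\pi\Lambda$ creases meet at $v$, so the oscillation of $\nabla V$ near $v$ is at most $\Lambda^C\alpha_\gamma$. As $V-l$ has an extremum at $v$, also $|\nabla(V-l)|\le\Lambda^C\alpha_\gamma$ there. For $p\ge0$ set
\[
J_p(\phi):=\sum_\gamma\alpha_\gamma^2\,\frac{|\gamma|}{r_\gamma}\Bigl(1+\frac{\alpha_\gamma r_\gamma}h\Bigr)^p.
\]

\begin{lemma}\label{round}
For a $\Lambda$-regular origami $\phi$ there is a locally Lipschitz field $\phi'=(U',V')$, $\Lambda^C$-close to it, such that $V'\in C^{1,1}_{\rm loc}(\mathcal O)$ and
\[
\int_{\mathcal O}|E_0(\phi')|^2+h^2|\nabla^2V'|^2\le\Lambda^Ch^2J_2(\phi).
\]
\end{lemma}

\begin{proof}
Around each vertex $v$ take the disc of radius $R_v:=\Lambda^{-4}r_\gamma$, where $\gamma$ is one of the creases at $v$. Around each crease take the strip $|\eta|\le\Lambda^{-C}r_\gamma$. By a) and b), the discs are disjoint and meet only the strips of their own creases. For large $C$ the strips are disjoint outside the concentric discs of radii $R_v/2$.

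Outside these smaller discs, replace the fold in each strip by the copy of $P_g$, with $g$ as in (\ref{profile}). This creates no strain, and the bending term is at most $\Lambda^Ch^2\alpha_\gamma^2|\gamma|/r_\gamma$.

In the disc around $v$, pass to the frame of one of the creases at $v$. Multiply the field by a cut-off function that vanishes for $|x-v|\le R_v/2$ and equals $1$ near $|x-v|=R_v$. In the disc $|\nabla V'|^2+|\nabla U'|\le\Lambda^C\alpha_\gamma^2$, and the derivatives of the cut-off add at most $\Lambda^C\alpha_\gamma/r_\gamma$ to $|\nabla^2V'|$. The disc thus contributes at most $\Lambda^C(\alpha_\gamma^4r_\gamma^2+h^2\alpha_\gamma^2)$.
\end{proof}

The next lemma lowers the exponent $p$.

\begin{lemma}\label{refine}
Let $0<p\le2$, $p':=p/(1+p)$ and $0<\e\le1$. For a $\Lambda$-regular origami $\phi$ there is a $\Lambda'$-regular origami $\phi'$, where $\Lambda':=C_\e\Lambda^Ch^{-\e}$, such that
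\[
J_p(\phi')\le\Lambda'J_{p'}(\phi).
\]
Moreover, $\phi'$ is $\Lambda'$-close to $\phi$, and each of its neighbourhoods $N_{\gamma'}$ lies in some $N_\gamma$.
\end{lemma}

\begin{proof}
{\bf Construction.} Put $s_\gamma:=r_\gamma(1+\alpha_\gamma r_\gamma/h)^{-p'}$. For creases with a common vertex these numbers differ by a factor of at most $\Lambda^3$. Cap each vertex at height $\Lambda^{-C_1}\alpha_\gamma s_\gamma$, where $\gamma$ is one of its creases. For large $C_1$ the caps lie in the smaller discs of the previous proof.

Near the vertex, the radial derivative of $|V-l|$ is at least $\alpha_\gamma/\Lambda$ and its gradient is at most $\Lambda^C\alpha_\gamma$. Hence, up to factors $\Lambda^C$, the creases of a cap have length $s_\gamma$ and amplitude $\alpha_\gamma$, those that meet do so at angles of order one, and those that do not meet are at distance $s_\gamma$. For the same reason the charts produced by capping have distortion at most $\Lambda^C$. So for large $C_2$ the part of $\gamma$ between its caps is prepared with width $\rho_\gamma:=\Lambda^{-C_2}s_\gamma$, and the squares and strips of different creases are disjoint.

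Fix $k\ge6C_0^2$, and let $n=n_\gamma\ge0$ be the least integer with $k^{-n}\alpha_\gamma s_\gamma\le h$. Then $n\le1+\log(\Lambda/h)/\log k$. For any absolute constant $C_3$ we can therefore choose $k$, depending on $\e$, so that
\begin{equation}\label{depth}
C_3^{\,n}\le C_3\Lambda h^{-\e}.
\end{equation}
Split $\gamma$, then split the resulting parallel creases, and so on, $n$ times in all. This defines $\phi'$.

After $j$ steps there are at most $(3k)^j$ parallel creases. Their amplitudes are at most $(C_0/k)^j\alpha_\gamma$, and they are prepared with width $\rho_j:=(c_0/k)^j\rho_\gamma$. The matrices of the charts at their ends are
\begin{equation}\label{charts}
A_j=(k/c_0)^j\diag(16^{-j},1)A_0,\qquad|A_j|\le\Lambda^C/\rho_j,\qquad|A_j^{-1}|\le\Lambda^C16^j\rho_j.
\end{equation}
We call the parallel creases of the last step long, and set $r_{\gamma'}:=\rho_n$ for them. All other creases of $\phi'$ are short, and for them $r_{\gamma'}:=|\gamma'|$.

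{\bf Regularity.} The caps were dealt with above. Each $\psi_\pm$ has finitely many creases and vertices. Its angles, its ratios of amplitudes, the distances between its disjoint creases and, by Lemma \ref{pointed}, its constants in c) are therefore controlled in terms of $k$.

In the chart of a splitting, that splitting and all later ones change the field only in $[-K,K]^2\cup H$. This set is at distance at least $3$ from the complement of $\mathcal K$. The only other earlier creases that meet $\mathcal K$ are the three that enter the square, and these become unbounded creases of $\psi_\pm$. By Property 3 they do not meet the sets $(\xi^i)^{-1}(\mathcal K)$ of the next step.

It follows that each crease of $\phi'$ is determined by at most two consecutive steps, counting the caps as step zero. Its length and its distance from the creases that do not meet it are bounded below by $c_k>0$ in the charts of those steps. Its amplitude is comparable, in the same charts, to the amplitudes of the creases that meet it. So all the ratios in Definition \ref{regular} are bounded by $C_k$ times a fixed power of the distortion, that is, by $C_k\Lambda^CC^n$. By (\ref{depth}), $\phi'$ is $\Lambda'$-regular.

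By (\ref{charts}), a copy inserted at step $j+1$ satisfies, in its own frame,
\begin{equation}\label{gradients}
|\nabla V'|^2+|\nabla U'|\le C_k\Lambda^C(C_0/k)^{2j}\alpha_\gamma^2.
\end{equation}
The frames of consecutive steps differ by amounts of the same order, which are summable in $j$. All changes take place within distance $r_\gamma/(2\Lambda)$ of $\gamma$. This proves the last two assertions of the lemma.

{\bf The estimate.} The long creases coming from $\gamma$ have $\alpha_{\gamma'}r_{\gamma'}\le h$. Their contribution to $J_p(\phi')$ is at most
\[
4(3k)^n\Bigl(\frac{C_0}k\Bigr)^{2n}\alpha_\gamma^2\,\frac{|\gamma|}{\rho_n}
=4\Lambda^{C_2}\Bigl(\frac{3C_0^2}{c_0}\Bigr)^n\alpha_\gamma^2\,\frac{|\gamma|}{r_\gamma}\Bigl(1+\frac{\alpha_\gamma r_\gamma}h\Bigr)^{p'}.
\]
The base of the $n$-th power on the right does not depend on $k$, so (\ref{depth}) applies.

Step $j+1$ creates at most $C_k(3k)^j$ short creases, whose amplitudes are bounded by (\ref{gradients}). All short creases have $\alpha_{\gamma'}r_{\gamma'}\le C_k\Lambda^C\alpha_\gamma s_\gamma$. Together with those of the caps, they contribute at most
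\[
C_k\Lambda^C\sum_{j\ge0}\Bigl(\frac{3C_0^2}k\Bigr)^j\alpha_\gamma^2\Bigl(1+\frac{\alpha_\gamma s_\gamma}h\Bigr)^p
\le C_k\Lambda^C\alpha_\gamma^2\Bigl(1+\frac{\alpha_\gamma r_\gamma}h\Bigr)^{(1-p')p}.
\]
Since $(1-p')p=p'$ and $r_\gamma\le|\gamma|$, summation over $\gamma$ completes the proof.
\end{proof}

\begin{theorem}\label{regularise}
Let $\phi$ be a $\Lambda$-regular origami and $\e>0$. With $M:=C_{\Lambda,\e}h^{-\e}$, there is a locally Lipschitz field $\phi'=(U',V')$, $M$-close to $\phi$, such that $V'\in C^{1,1}_{\rm loc}(\mathcal O)$ and
\[
\int_{\mathcal O}|E_0(\phi')|^2+h^2|\nabla^2V'|^2\le Mh^2J_0(\phi).
\]
If $\phi$ is invariant under a translation combined with a change of frame, then so is $\phi'$, and the estimate holds per period.
\end{theorem}

\begin{proof}
The numbers $p_j:=2/(2j+1)$ satisfy $p_{j+1}=p_j/(1+p_j)$. Choose $m$ with $p_m\le\e/2$. Apply Lemma \ref{refine} with $p=p_{m-1},\dots,p_0=2$ in turn, with a small $\e'$ in place of $\e$, and then apply Lemma \ref{round}. The bounds on the gradients compose, since the neighbourhoods are nested.

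The exponents $C$ in these lemmas are absolute. Hence the product of all constants is at most $C_{\Lambda,m,\e'}h^{-C_m\e'}$, and we choose $\e'$ with $C_m\e'\le\e/2$. Finally, $J_{p_m}(\phi)\le(2\Lambda/h)^{\e/2}J_0(\phi)$. All operations are local and commute with changes of frame, so they can be carried out periodically.
\end{proof}

\section{Minimal energy and the ``Maxwell'' strain}

We first show that the whole shortening can be absorbed in one narrow ring.

\begin{lemma}\label{ring}
Let $\e>0$ and $M:=C_\e h^{-\e}$. There are $\ell\in[c\lambda^{1/3},C\lambda^{1/3}]$, $a\in[c,C]$ with $a\ell\le L/4$, and functions $u\in W^{1,\infty}$, $w\in H^2$ on $(-L/2,L/2)\times(\R/2\pi\mathbb Z)$ such that
\begin{gather}
w=0,\quad u=\mp\tfrac12\lambda Le_1\qquad\text{for }\pm x_1\ge a\ell,\notag\\
\|E(u,w)\|^2+h^2\|\nabla^2w\|^2\le Mh^2\ell,\label{ringenergy}\\
|\nabla w|^2+|\nabla u|+|w|+\ell^{-1}|u_2|\le M\ell^2.\label{ringsup}
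\end{gather}
\end{lemma}

\begin{proof}
The substitution
\[
V=w+\tfrac12x_2^2,\qquad U=u-\bigl(x_2w+\tfrac16x_2^3\bigr)e_2
\]
gives $E_0(U,V)=E(u,w)$. It turns translations of $(u,w)$ into translations combined with changes of frame. For two points at which $u_2=0$ one computes
\begin{equation}\label{qcyl}
q=\Delta x_1\Delta u_1+\tfrac12(\Delta w)^2-\overline w\,(\Delta x_2)^2-\tfrac1{24}(\Delta x_2)^4,
\end{equation}
where $\Delta$ denotes the difference and $\overline w$ the mean of the two values.

Let $\ell=2\pi/N$ with $N\in\mathbb N$, let $a>0$, and put $\ell_j:=2^{-j}\ell$. For $j\ge0$ take two rows of nodes, which coincide when $j=0$,
\[
x_1=\pm a(\ell-\ell_j),\qquad x_2\in\ell_j(\mathbb Z+\tfrac12),
\]
and prescribe on them
\[
w=-\frac{\ell_j^2}{24},\qquad u_1=\mp\frac{\ell^3-\ell_j^3}{224\,a},\qquad u_2=0.
\]
Join each node to its neighbours in the same row and to the two nearest nodes of the next finer row. This divides the band between rows $j$ and $j+1$ into triangles and trapezia.

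For neighbours in one row, (\ref{qcyl}) vanishes. For two corners of one piece that lie in different rows, $|\Delta x_2|$ equals $\ell_j/4$ or $3\ell_j/4$, and $\overline w=-5\ell_j^2/192$. In both cases the last two terms in (\ref{qcyl}) add up to $3\ell_j^4/2048$. Also $\frac12(\Delta w)^2=\ell_j^4/2048$ and $\Delta x_1\Delta u_1=-\ell_j^4/512$, so again $q=0$. The form $q$ has signature $(3,2)$, so it does not vanish on any three-dimensional subspace. Hence the values of $(U,V)$ at the corners of each piece are those of an affine field, and this field has $E_0=0$. We obtain an origami $\phi$ on $\mathcal O:=\{|x_1|<a\ell\}$.

The total shortening is $\ell^3/(112a)$. Choose $N:=\lceil C\lambda^{-1/3}\rceil$ and $a:=\ell^3/(112\lambda L)$, with $C$ so large that $a\ell\le L/4$.

The origami is self-similar and periodic, and $a$ enters only through a dilation of $x_1$. Therefore it is $\Lambda$-regular with $r_\gamma=|\gamma|$ and $\Lambda\le C$. We take $\Lambda$ so large that the sets $N_\gamma$ miss the centres of the pieces. Per period $2\pi$, the $j$-th bands contain at most $C/\ell_j$ creases, of amplitudes at most $C\ell_j$. Thus $J_0(\phi)\le C\sum_j\ell_j\le C\ell$.

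Now apply Theorem \ref{regularise} and return to the variables $(u,w)$. Since $|\nabla^2w|\le|\nabla^2V'|+1$, we obtain (\ref{ringenergy}) on $\mathcal O$. The new field is $M$-close to $\phi$ and agrees with it at the centres of the pieces. This gives (\ref{ringsup}) on the $j$-th bands, with $\ell_j$ in place of $\ell$ and a larger $C_\e$. In particular, $w$ and $\nabla w$ tend to zero at $\partial\mathcal O$, and $u$ tends to $\mp\frac12\lambda Le_1$. We extend $u$ and $w$ by these values.
\end{proof}

\begin{theorem}[Von K\'arm\'an--Donnell theory]\label{mainD}
For all $h,\lambda\in(0,1]$ and $\e>0$ the following estimates hold.
\begin{enumerate}
\item {\bf Lower bound.} $m_{\rm D}(h,\lambda)\ge c\min\{\lambda^2,h^2\lambda^{1/3}\}$ and $\lambda_{\rm M}(h)\ge c\,h^{6/5}$.
\item {\bf Upper bound.} $m_{\rm D}(h,\lambda)\le\min\{\lambda^2,C_\e h^{2-\e}\lambda^{1/3}\}$ and $\lambda_{\rm M}(h)\le C_\e h^{6/5-\e}$.
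\end{enumerate}
\end{theorem}

\begin{proof}
{\bf Lower bound.} We use Theorem \ref{key} with $d=w$ and $G=E:=E(u,w)$. By periodicity $D=2\int_0^LE_{11}\,dx_1$, so that $S\le C\|E\|^2$. For $\ell=h^{2/5}$ the estimate (\ref{keyest}) gives
\[
\|\partial_1w\|^2\le C\bigl(h^{4/5}B+h^{-1/5}\sqrt{SB}\bigr)\le Ch^{-6/5}\bigl(\|E\|^2+h^2\|\nabla^2w\|^2\bigr),
\]
which is the bound on $\lambda_{\rm M}$.

Next suppose that $\mathcal D(u,w)\le\lambda^2/4$. Then $S\le C\lambda^2$. The mean of $E_{11}$ is at least $\lambda/2$, so $\|\partial_1w\|^2\ge\lambda|\omega|$. For $\ell=\lambda^{1/3}$ the estimate (\ref{keyest}) becomes $1\le C(B/\ell+\sqrt{B/\ell})$. Hence $B\ge c\ell$ and $\mathcal D(u,w)\ge ch^2\lambda^{1/3}$.

{\bf Upper bound.} With $u,w$ from Lemma \ref{ring}, the pair $(u+\lambda x_1e_1,w)$ is periodic, and by (\ref{ringenergy}) its energy is at most $C_\e h^{2-\e}\lambda^{1/3}$. This is less than $\lambda^2$ as soon as $\lambda^{5/3}>C_\e h^{2-\e}$, which gives the bound on $\lambda_{\rm M}$ for small $h$. For the remaining $h$ it suffices to note that $\lambda_{\rm M}(h)\le\lambda_{\rm M}(1)<\infty$.
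\end{proof}

\begin{remark}\label{loss}
The upper bound on $m_{\rm D}$ is false for $\e=0$. Indeed, suppose that $\lambda$ is fixed and $\mathcal D(u_h,w_h)\le Ch^2$ along a sequence $h\to0$. A subsequence of $\nabla w_h$ converges weakly in $H^1$ to some $\nabla w$, and the mean of $(\partial_1w)^2$ is $2\lambda$. Passing to the limit in (\ref{gauss}) gives $\det(e_2\otimes e_2+\nabla^2w)=0$. By \cite[Theorem 7.1]{CC} this implies $\partial_1w=0$, a contradiction.
\end{remark}

\begin{theorem}[Three-dimensional elasticity]\label{main3d}
For all $h,\lambda\in(0,1]$ and $\e>0$ the following estimates hold.
\begin{enumerate}
\item {\bf Lower bound.} $m_{\rm 3d}(h,\lambda)\ge c\min\{\lambda^2,h^2\lambda^{1/3}\}$.
\item {\bf Upper bound.} $m_{\rm 3d}(h,\lambda)\le\min\{C\lambda^2,\ C_\e h^{-\e}(h^2+\lambda^2)\lambda^{1/3}\}$.
\end{enumerate}
In particular, for $\lambda=h^\beta$ the ratio $m_{\rm 3d}/\lambda^2$ stays bounded away from zero as $h\to0$ if $\beta\ge6/5$, and tends to zero if $0<\beta<6/5$.
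\end{theorem}

\begin{proof}
{\bf Lower bound.} Suppose that $\mathcal N(f)\le\delta\min\{\lambda^2,h^2\lambda^{1/3}\}$ for a small $\delta>0$. Take $B,d,G$ from Theorem \ref{smooth}, so that $B\le\delta\lambda^{1/3}$ and $\|G\|^2\le C\delta\lambda^2$. Write $d=d_1e_1+t\tau+wn$. The functions $t$ and $w$ are periodic, with $H^2$-norms at most $C\sqrt B$. We have
\begin{gather*}
G_{11}=\partial_1d_1+\tfrac12|\partial_1d|^2,\qquad G_{22}=\partial_2t-w+\tfrac12|\partial_2d|^2,\\
2G_{12}=\partial_2d_1+\partial_1t+\partial_1d\cdot\partial_2d.
\end{gather*}
The first identity gives $D=2\lambda L+2\int_0^LG_{11}\,dx_1$. Hence $S\le C\lambda^2$ and, for small $\delta$,
\begin{equation}\label{excess}
c\lambda\le\|\partial_1d\|^2=\|\partial_1d_1\|^2+\|\partial_1t\|^2+\|\partial_1w\|^2\le C\lambda.
\end{equation}
We show that each of the three terms in the sum is at most $C\sqrt\delta\,\lambda$.

For $\partial_1w$ this follows from Theorem \ref{key} with $\ell=\lambda^{1/3}$. The Ladyzhenskaya and Sobolev inequalities give
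\[
\int_\omega|\partial_1d|^4\le C\lambda B,\qquad\int_\omega|\partial_1d|^2|\partial_2d|^2\le C\sqrt{\lambda B}\,B\le C\delta\lambda.
\]
The identities for $G_{11}$ and $G_{12}$ now yield
\[
\|\partial_1d_1\|^2+\|\partial_2d_1+\partial_1t\|^2\le C\delta\lambda.
\]
Integrating by parts, we obtain
\[
\|\partial_1t\|^2\le\|\partial_2d_1+\partial_1t\|^2-2\int_\omega\partial_2t\,\partial_1d_1.
\]
By the identities for $G_{11}$ and $G_{22}$ and the bound $\sup|w|\le C\sqrt B$,
\[
\Bigl|\int_\omega\partial_2t\,\partial_1d_1\Bigr|\le\|\partial_2t\|\,\|G\|+\int_\omega\bigl(|G|+|w|+|\partial_2d|^2\bigr)|\partial_1d|^2\le C\sqrt\delta\,\lambda.
\]
Altogether $\|\partial_1d\|^2\le C\sqrt\delta\,\lambda$, which contradicts (\ref{excess}) if $\delta$ is small enough.

{\bf Upper bound.} The deformation $\Phi-\lambda x_1e_1$ has energy at most $C\lambda^2$. Take $u,w,\ell$ and $M\ge1$ from Lemma \ref{ring}, and put $\theta:=\sqrt M\,\ell$. Since $\e$ is arbitrary, it suffices to prove that
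\[
m_{\rm 3d}\le CM^3(h^2+\lambda^2)\lambda^{1/3}.
\]
If $\theta\ge c$, this follows from the bound $C\lambda^2$. We may therefore assume that $\theta$ is small. For $|x_1|\le L/2$ set
\[
F:=\sigma+u_1e_1+u_2\tau+wn,\qquad\widetilde n:=\frac{n-\partial_1w\,e_1-\partial_2w\,\tau}{\sqrt{1+|\nabla w|^2}},\qquad f:=F+x_3\widetilde n.
\]
For $\pm x_1\ge a\ell$ we have $f=\Phi\mp\frac12\lambda Le_1$. Hence $f$ extends to an admissible deformation that has no energy outside the ring. Inside the ring
\begin{align*}
\partial_1F&=(1+\partial_1u_1)e_1+\partial_1u_2\,\tau+\partial_1w\,n,\\
\partial_2F&=\partial_2u_1\,e_1+(1+\partial_2u_2-w)\tau+(\partial_2w+u_2)n.
\end{align*}
By (\ref{ringsup}), $\nabla F^\top\nabla F={\rm Id}+2E(u,w)+O(\theta^4)$ and $\widetilde n\cdot\partial_iF=O(\theta^3)$. The matrix $(\nabla F|\widetilde n)$ has positive determinant, and $|\nabla\widetilde n|\le C(1+|\nabla^2w|)$. Therefore
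\[
\dist\bigl(\nabla f(\nabla\Phi)^{-1},{\rm SO}(3)\bigr)\le C\bigl(|E(u,w)|+\theta^3+h+h|\nabla^2w|\bigr).
\]
The ring has area at most $C\ell$, so (\ref{ringenergy}) gives $\mathcal N(f)\le C(Mh^2+M^3\ell^6)\ell$, as required.
\end{proof}

\end{document}
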